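\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}

\def\F{\mathbb F}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cN{\mathcal N}
\def\gen#1{\langle #1\rangle}
\def\ol{\overline}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Frobenius traces of split abelian surfaces]
{Frobenius traces of split abelian surfaces and a reciprocity law for
pairs of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 11G05; secondary 11G10, 11G18, 14F22}

\begin{abstract}
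Let $E$ and $E'$ be any two elliptic curves over $\Q$. By attaching a
sum of two Hilbert symbols to a pair of elliptic curves and evaluating
it along the Hecke orbit of $E$, we prove that $a_p(E)+a_p(E')=0$ for
infinitely many primes $p$. It follows that every abelian surface over
$\Q$ that is not geometrically simple has Frobenius trace zero at
infinitely many primes.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over $\Q$, and for a prime $p$ of good
reduction let $a_p(A)$ be the trace of Frobenius on its Tate module.
When $A$ is an elliptic curve without complex multiplication, Lang and
Trotter \cite{LT} conjectured that the number of primes $p\le x$ at
which $a_p(A)$ takes a given value is asymptotic to a constant times
$\sqrt x/\log x$. The conjecture was extended to generic abelian
varieties in \cite{CDSS} and to products $E\times E'$ of elliptic
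curves by Chen, Jones, and Serban \cite{CJS}, who expect this order of
growth also for the value $0$. For such products, upper bounds are given
in \cite{CJS,CW}. On the other hand, for a general pair it has not been
known that the value $0$, or any other given value, is taken infinitely
often. Two methods have so far produced infinite sets of primes of this
kind.

The first is due to Elkies \cite{Elkies1,Elkies2}, who applied
quadratic reciprocity to values of class polynomials and showed that an
elliptic curve over a number field with a real place has infinitely
many supersingular primes. It has been carried over to other modular
and Shimura curves in \cite{BG,Jao,LMPT}. Recently F.~Chen \cite{Chen}
treated certain Shimura curves of arbitrary genus by combining Hilbert
reciprocity with the action of Hecke operators on real divisors modulo
$2$. These results concern one-dimensional families. For two unrelated
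non-CM elliptic curves, the primes with $a_p(E)+a_p(E')=0$ are expected
to be almost all ordinary.

The second is Arakelov theory. Charles \cite{Charles} proved that two
elliptic curves over a number field have geometrically isogenous
reductions at infinitely many primes. David, Fu, and Wang \cite{DFW}
have shown that the number of such primes up to $x$ is
$\gg(\log\log x)^\eta$ for every $\eta<1/2$, and Shankar and Tang
\cite{ST} proved an analogue of Charles' theorem for abelian surfaces
with real multiplication. At an ordinary prime found by Charles'
method, the Frobenius eigenvalues of the two curves differ by a root of
unity. The method sees only the $j$-invariants, so it does not say
which root of unity occurs.

In this paper we show that the root of unity can be taken to be $-1$.

\begin{Theorem}\label{thm:main}
Let $E$ and $E'$ be elliptic curves over $\Q$. Then there are
infinitely many primes $p$ such that
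$$
  a_p(E)+a_p(E')=0.
$$
\end{Theorem}

For $E=E'$ this is Elkies' theorem over $\Q$, which we invoke when the
two curves are geometrically isogenous. In general it strengthens
Charles' theorem over $\Q$. The proof is completed in Section
\ref{sec:proof}. In Section \ref{sec:further} we deduce the following.

\begin{Theorem}\label{thm:surfaces}
Let $A$ be an abelian surface over $\Q$ that is not simple over
$\ol\Q$. Then $a_p(A)=0$ for infinitely many primes $p$. In particular,
a curve of genus $2$ over $\Q$ that covers an elliptic curve over
$\ol\Q$ has exactly $p+1$ points over $\F_p$ for infinitely many $p$.
\end{Theorem}

As in \cite{Charles}, we look for primes dividing the values
$\Phi_m(j(E),j(E'))$ of the modular polynomials. In place of a height
formula we use an exact identity $\sum_v\theta_v(m)=0$ in $\F_2$, with
one term for each place of $\Q$. It is constructed in Section
\ref{sec:symbol}. At a good prime, $\theta_p(m)$ detects isogenies
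between the reductions that are sent to their negatives by a power of
Frobenius. Section \ref{sec:good} shows that, for all but finitely many
$p$, this forces either $a_p(E)=-a_p(E')$ or a strong restriction on
$m$. Section \ref{sec:bad} shows that finitely many primes can be
removed from the identity by taking a linear combination of degrees
$m$, up to an explicit term at multiplicative primes. The real term
survives every such combination, because it jumps at an irrational
number built from the periods of $E$ and $E'$.

\begin{Remark}
Twisting $E'$ shows that for every quadratic character $\chi$ there are
infinitely many $p$ with $a_p(E)=-\chi(p)a_p(E')$. Our argument does
not give infinitely many $p$ with $a_p(E)=a_p(E')$. We also do not
treat geometrically simple surfaces, and we prove no lower bound for
the number of primes up to $x$.
\end{Remark}

\section{A reciprocity law for pairs of elliptic curves}
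\label{sec:symbol}

Let $k$ be a field of characteristic $0$. For $a,b\in k^\times$, let
$(a,b)\in\Br(k)[2]$ be the class of the quaternion algebra, written
additively. If $k$ is a local field, we regard this class as an element
of $\F_2$. For elliptic curves $A$ and $B$ over $k$ with
$j(A)\ne j(B)$, define
$$
  \gen{A,B}_k=\big((j(B)-j(A))\Delta(B),\,c_6(A)\big)
             +\big((j(A)-j(B))\Delta(A),\,c_6(B)\big).
$$
A change of Weierstrass equation multiplies $\Delta$ and $c_6$ by
squares, so this depends only on $A$ and $B$. Since
$j-1728=c_6^2/\Delta$, we have
\begin{equation}\label{eq:square}
  (j(B)-j(A))\Delta(B)=c_6(B)^2-c_6(A)^2\Delta(B)/\Delta(A).
\end{equation}
Thus, if the second entry of one of the two symbols vanishes, its first
entry is a nonzero square. We define such a symbol to be $0$.

\begin{Lemma}\label{lem:tame}
Let $k$ be a finite extension of $\Q_p$ with $p\ge5$. Suppose that $A$
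and $B$ have good reduction and that $j(B)\not\equiv0,1728$ modulo the
maximal ideal. If the reduction of $A$ is the nontrivial quadratic
twist of that of $B$, then $\gen{A,B}_k=\ord_k(j(A)-j(B))\bmod2$.
Otherwise $\gen{A,B}_k=0$.
\end{Lemma}

\begin{proof}
Take minimal equations, so that $\Delta(A)$, $\Delta(B)$, and $c_6(B)$
are units. If $j(A)\not\equiv j(B)$, then in each symbol either both
entries are units or, by \eqref{eq:square}, the first is a square. If
$j(A)\equiv j(B)$, then $c_6(A)$ is a unit and the reductions differ by
the quadratic twist by $c_6(A)c_6(B)$. The formula for the tame symbol
gives the result.
\end{proof}

Next let $A$ be an elliptic curve over $\R$. Up to a real factor, its
period lattice is $L_+(s)=\Z+\Z is$ if $\Delta(A)>0$ and
$L_-(s)=\Z+\Z(1+is)/2$ if $\Delta(A)<0$, for a unique $s=s(A)>0$.

\begin{Lemma}\label{lem:real}
We have $\gen{A,B}_\R=1$ if and only if $\Delta(A)\Delta(B)>0$ and
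$s(A)s(B)<1$.
\end{Lemma}

\begin{proof}
Put $u=c_6/\sqrt{|\Delta|}$, so that
$j-1728=\operatorname{sgn}(\Delta)u^2$. If the discriminants have
opposite signs, both first entries are positive. Otherwise they have
the signs of $u(B)^2-u(A)^2$ and $u(A)^2-u(B)^2$, and so
$\gen{A,B}_\R=1$ exactly when $u(A)+u(B)<0$.

For a fixed sign of $\Delta$, each of $u\in\R$ and $s\in(0,\infty)$
classifies the curves over $\R$. Hence $s\mapsto u$ is a continuous
bijection. It is increasing, because the $q$-expansions show that
$u\to+\infty$ as $s\to\infty$. Multiplying the lattice by $i$ replaces
$(s,u)$ by $(1/s,-u)$. Therefore $u(A)<-u(B)$ means $s(A)<1/s(B)$.
\end{proof}

Until the end of Section \ref{sec:bad}, we fix elliptic curves $E$ and
$E'$ over $\Q$ such that \emph{$E$ and $E'$ are not isogenous over
$\ol\Q$ and $E'$ has no complex multiplication}. We write
$j,\Delta,c_6$ and $j',\Delta',c_6'$ for the invariants of their
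minimal equations. Note that $c_6'\ne0$.

An elliptic curve $A$ over $k$ has $\psi(m)=m\prod_{r|m}(1+1/r)$ cyclic
subgroups $C\subset A(\ol k)$ of order $m$, and $\psi(m)$ is even for
$m\ge3$. The quotient $A/C$ is defined over the field of definition
$k(C)$ of $C$, and $\Phi_m(j(A),Y)=\prod_C(Y-j(A/C))$. If
$\Phi_m(j(A),j')\ne0$, we set
$$
  \theta_k(A,m)=\sum_{|C|=m}\cores_{k(C)/k}\gen{A/C,E'}_{k(C)}
  \in\Br(k)[2].
$$
Here and below, \emph{sums} over $C$ run over representatives of the
Galois orbits of cyclic subgroups, while \emph{products} run over all
of them. This construction commutes with extension of $k$. Write
$\theta_v(m)=\theta_{\Q_v}(E,m)\in\F_2$ for a place $v$ of $\Q$. These
are the local invariants of the class $\theta_\Q(E,m)$. Hence almost
all of them vanish, and
\begin{equation}\label{eq:reciprocity}
  \sum_v\theta_v(m)=0\qquad\text{for all }m\ge1.
\end{equation}

Over $p$-adic fields, corestriction preserves invariants and
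restriction multiplies them by the degree. For such a field $k$ we
therefore have, whenever the terms are defined,
\begin{align}
  \sum_{|C|=n}\theta_{k(C)}(A/C,m)&=\theta_k(A,nm)
  &&\text{if }\gcd(n,m)=1,\label{eq:coprime}\\
  \sum_{|C|=r}\theta_{k(C)}(A/C,m)&=\theta_k(A,rm)+r\,\theta_k(A,m/r)
  &&\text{if $r$ is prime and }r^2|m.\label{eq:hecke}
\end{align}
Indeed, in \eqref{eq:hecke} the composite isogenies consist of each
cyclic isogeny of degree $rm$, taken once, and of $r$ times each cyclic
isogeny of degree $m/r$, taken $r$ times.

\begin{Proposition}\label{prop:real}
Let $\xi=s(E)s(E')$, and let $\delta\in\{0,1,2\}$ count the negative
numbers among $\Delta$ and $\Delta'$. Then $\xi$ is irrational, and for
$8|m$ we have
$$
  \theta_\infty(m)=\#\{(a,b)\in\Z_{>0}^2:\ ab=m/2^\delta,\ \gcd(a,b)=1,
  \ a\xi<b\}\bmod2.
$$
\end{Proposition}

\begin{proof}
If $\xi$ were rational, the two period lattices would be commensurable
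after a complex scaling, and the curves would be geometrically
isogenous.

Only real subgroups contribute to $\theta_\infty(m)$. For an odd prime
power $r^n$, a real elliptic curve has two real cyclic subgroups of
order $r^n$. Dividing by them preserves the sign of the discriminant
and multiplies $s$ by $r^{\pm n}$. The real $2$-isogenies lead from
$L_+(s)$ to $L_+(2s)$, $L_+(s/2)$, and $L_-(s)$, and from $L_-(s)$ only
to $L_+(s)$. A real cyclic subgroup of order $2^n$ is a chain of $n$
such steps without backtracking. So for $n\ge3$, exactly two such
subgroups of $E$ give a quotient whose discriminant has the sign of
$\Delta'$, and they multiply $s$ by $2^{\pm(n-\delta)}$. Consequently
the real $C$ of order $m$ with $\Delta(E/C)\Delta'>0$ correspond to the
coprime factorizations $ab=m/2^\delta$, with $s(E/C)=s(E)a/b$. Now
apply Lemma \ref{lem:real}.
\end{proof}

\section{Local terms at almost all primes}\label{sec:good}

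Let $K_2=\Q(i)$ and $K_3=\Q(\sqrt{-3})$. For $d\in\{2,3\}$, the field
$K_d$ has $2d$ roots of unity, and $d$ is its only ramified prime. The
field $K_d(\Delta^{1/d},\Delta'^{1/d})$ is abelian over $K_d$ and
generalized dihedral over $\Q$, so it lies in a ring class field of
$K_d$ \cite[Theorem 9.18]{Cox}. Fix an integer $M_0$ such that, for
both values of $d$, it lies in the ring class field of conductor $M_0$.

Let $S$ be any finite set of primes that contains the divisors of
$6M_0\Delta\Delta'$ and the primes modulo which $j'$ is $0$ or $1728$.
Let $\cN$ be the set of positive integers all of whose prime factors
lie in $S$ or are congruent to $11$ modulo $12$.

\begin{Proposition}\label{prop:good}
Let $m\in\cN$ and $p\notin S$. Suppose that $\theta_p(m)\ne0$ and
$a_p(E)\ne-a_p(E')$. Then the reductions of $E$ and $E'$ modulo $p$ are
ordinary, and their endomorphism rings are orders in the same field
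$K_d$, where $d=2$ or $3$. The conductors $f$ and $f'$ of these orders
have the following properties.
\begin{enumerate}
\item They are coprime.
\item Either $m=ff'$ or $m=dff'$.
\item Neither of them is divisible by $M_0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\ol E$ and $\ol E'$ be the reductions, $\pi$ and $\pi'$ their
Frobenius endomorphisms, and $\Lambda=\Hom_{\ol\F_p}(\ol E,\ol E')$.
Let $\sigma$ be the Frobenius automorphism of $\ol\F_p$. By Lemma
\ref{lem:tame}, some $E/C$ reduces to the nontrivial quadratic twist of
$\ol E'$ over some field $\F_{p^n}$. This gives $\lambda\in\Lambda$ of
degree $m$ with $\sigma^n\lambda=-\lambda$.

If the reductions were supersingular, both traces would vanish, since
$p\ge5$. So they are ordinary, $\lambda$ identifies their endomorphism
algebras with one imaginary quadratic field $K$, and $\Lambda\otimes\Q$
is a line over $K$. On this line $\sigma$ acts as multiplication by
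$\zeta=\pi'/\pi$. We have $\zeta^n=-1$, and $\zeta\ne-1$ because
$a_p(E)\ne-a_p(E')$. Hence $K=K_d$ and $\zeta$ has order $2d$, with
$d=2$ or $3$. Since $p$ splits in $K_d$, it is not congruent to $11$
modulo $12$, and so $p\nmid m$. Moreover, $\Lambda$ is a module over
the principal ideal domain $\Z[\zeta]=\cO_K$. Write
$\Lambda=\cO_K\lambda_0$. The degree of $\lambda_0$ divides $m$.

Let $r\ne p$ be a prime, and put $\cO_a=\Z_r+r^a(\cO_K\otimes\Z_r)$. By
Tate's theorem \cite{Tate}, the $r$-adic Tate modules of $\ol E$ and
$\ol E'$ are isomorphic to $\cO_a$ and $\cO_b$, where $a=\ord_rf$ and
$b=\ord_rf'$, and $\Lambda\otimes\Z_r=\{x:x\cO_a\subset\cO_b\}$.
Passing to dual isogenies if necessary, suppose that $a\le b$. Then
this module is $r^{b-a}\cO_a$. It is stable under $\cO_K$, so $a=0$,
and its generator has cokernel $\cO_b/r^b\cO_0$, of order $r^b$. As
$f$, $f'$, and $\deg\lambda_0$ are prime to $p$, we obtain (1) and
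$\deg\lambda_0=ff'$.

We now compute $\theta_p(m)$. All the fields $\Q_p(C)$ are unramified.
The subgroups $C$ with $j(E/C)\equiv j'$ correspond to the pairs
$\pm\lambda$ of primitive elements of $\Lambda$ of degree $m$, and
their Galois orbits correspond to the orbits of
$\cO_K^\times=\gen\zeta$. Each such $\Q_p(C)$ has degree $d$, and
$\sigma^d\lambda=-\lambda$. By Lemma \ref{lem:tame}, the orbit
contributes $\ord_p(j(E/C)-j')$.

Let $W$ be the ring of Witt vectors of $\ol\F_p$, and let
$\Lambda_i\subset\Lambda$ be the group of homomorphisms $E\to E'$ over
$W/p^i$. Since $j'\not\equiv0,1728$, we have $j(E/C)\equiv j'\bmod p^i$
exactly when $E/C\simeq E'$ over $W/p^i$ (compare
\cite[Proposition 2.3]{GZ}), that is, exactly when
$\lambda\in\Lambda_i$. The group $\Lambda_i$ is stable under $\sigma$,
so it is an $\cO_K$-module. Suppose that $\lambda=\alpha\lambda_0$ lies
in $\Lambda_i$. Then so does $N(\alpha)\lambda_0$. Its lift kills the
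\'etale group scheme $E[N(\alpha)]$, so $\lambda_0\in\Lambda_i$. Thus
$\lambda\in\Lambda_i$ if and only if $\lambda_0\in\Lambda_i$, and all
orbits make the same contribution. Their number must therefore be odd.
It is the number of ideals of $\cO_K$ of norm $m/ff'$ that are
divisible by no rational prime. Complex conjugation pairs off such
ideals, except for $\cO_K$ and the prime above $d$. This proves (2).

Finally, suppose that $M_0$ divides $f$ or $f'$. Then $p$ is the norm
of an element of the order of conductor $M_0$, so it splits completely
in the ring class field of that order. Hence $\Delta$ and $\Delta'$ are
both $d$th powers modulo $p$. If $d=2$, then $\pi$ induces an even
permutation of the three points of order $2$. It fixes one of them,
because its trace is even, so it fixes them all. If $d=3$, then $\F_p$
contains the cube roots of $1$ and of $\Delta$, so $\pi$ acts on
$\ol E[3]$ through the quaternion subgroup of $\mathrm{SL}(2,\F_3)$
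\cite[Section 5.3]{Serre}. One of $\pm\pi$ is congruent to $1$ modulo
$\sqrt{-3}$, so it acts unipotently on $\ol E[3]$, and hence trivially.
In both cases $\pi\equiv\pm1\bmod d\cO_K$, and the same holds for
$\pi'$. Then $\zeta\equiv\pm1\bmod d\cO_K$, which is false for a root
of unity of order $2d$. This proves (3).
\end{proof}

\section{Local terms at the remaining primes}\label{sec:bad}

For a function $\theta:\Z_{>0}\to\F_2$, put
$(X_r\theta)(m)=\theta(rm)$. We call $\theta$ \emph{negligible} if
there are a nonzero polynomial $Q\in\F_2[X_2,X_3]$ and an integer
$M\in\cN$ such that $Q\theta$ vanishes on all multiples of $M$. Since
$\F_2[X_2,X_3]$ is a domain, a finite sum of negligible functions is
negligible.

If neither $j$ nor $j'$ is integral at $p$, let $q,q'\in p\Z_p$ be the
corresponding Tate parameters and set
\begin{equation}\label{eq:W}
  W_p(m)=\sum_{abe^2=m}\mu(e)\big(1-q^aq'^{-b},\,c_6c_6'\big)_{\Q_p}.
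\end{equation}
Here $q^a\ne q'^b$ because the curves are not geometrically isogenous.
For all other $p$, set $W_p=0$. This section proves the following.

\begin{Proposition}\label{prop:bad}
For every $p\in S$, the function $\theta_p-W_p$ is negligible.
\end{Proposition}

We need two lemmas. The first says that $\theta_k(A,m)$ is locally
constant in $A$, with a radius that depends on $m$ only through the
zeros of $\Phi_m$.

\begin{Lemma}\label{lem:deform}
Let $k$ be a finite extension of $\Q_p$, let $F_0,F_1\in k[x]$ be monic
cubics, and let $A_t$ be the curve $y^2=(1-t)F_0(x)+tF_1(x)$. Suppose
that for all $t\in\ol k$ with $|4t|\le1$, the curve $A_t$ is
nonsingular and $\Phi_m(j(A_t),j')\ne0$. Then
$\theta_k(A_0,m)=\theta_k(A_1,m)$.
\end{Lemma}

\begin{proof}
Let $\alpha=\theta_{k(t)}(A_t,m)$. Consider a closed point $P$ of the
affine line, with coordinate $t_P\in k(P)$, such that $|4t_P|\le1$.
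Near $P$, the scheme of cyclic subgroups of order $m$ is finite \'etale
and the quotients are smooth. At each point above $P$, all entries of
the symbols are units, except possibly $c_6(A_t/C)$. Where that entry
vanishes, its partner is a square in the completed local ring, by
\eqref{eq:square}. So $\alpha$ is unramified at $P$, and its value
there is $\theta_{k(P)}(A_{t_P},m)$.

By Faddeev's theorem \cite[Section 6.4]{GS}, a class in $\Br(k(t))$
with no residues on the affine line is constant. Hence
$$
  \alpha=\alpha_0+\sum_P\cores_{k(P)(t)/k(t)}(t-t_P,a_P),
$$
where $\alpha_0\in\Br(k)$, the finite sum runs over points with
$|4t_P|>1$, and $a_P\in k(P)^\times$ represents the residue at $P$. The
difference of the values at $1$ and $0$ is
$\sum_P\cores(1-1/t_P,a_P)$. It vanishes, because $|1/t_P|<|4|$ makes
$1-1/t_P$ a square in $k(P)$.
\end{proof}

The second lemma is needed only at $p=2$. It is a variant of the
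contraction property of Coleman's norm operator \cite{Coleman}. Let
$\Omega=\Z_2[[z]]$ and $G=\Q_2^\times\Omega^\times$. Let
$P\in\Omega[Y]$ be a monic cubic with $P\equiv(Y-z^2)(Y^2-z)\bmod2$.
Define a homomorphism $N:G\to G$ by $(Ng)(z)=\prod_{P(z,Y)=0}g(Y)$.
This is the norm from $\Omega[[Y]]/(P)$, which is free of rank $3$ over
$\Omega$.

\begin{Lemma}\label{lem:norm}
Let $M\in\cN$. Suppose that elements $g_m\in G$ are given for all
multiples $m$ of $M$, and that $g_{2m}/Ng_m$ is always a square in $G$.
Then for $z_0\in2\Z_2$ and $c\in\Q_2^\times$, any function equal to
$m\mapsto(g_m(z_0),c)_{\Q_2}$ on the multiples of $M$ is negligible.
\end{Lemma}

\begin{proof}
Reducing $P$ modulo $2$, we find for $g\in\Omega^\times$,
$h\in\Omega$, and $i\ge1$ that
$$
  Ng\equiv g^3\bmod2,\qquad
  N(1+2^ih)\equiv1+2^ih(z^2)\bmod2^{i+1}.
$$
So for any $g\in G$, the element $g'=Ng/g^3$ has the form $1+2h$. Then
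$g''=N^3g'/N^2g'$ is congruent to $1+2(h(z^8)-h(z^4))$ modulo $4$, and
we can write $g''=(1+2z^4h_1)(1+4h_2)$ with $h_1,h_2\in\Omega$.

The roots of $P(z_0,Y)$ have valuation at least $1/3$. Hence the values
of $1+2z^4h_1$ and $N(1+2z^4h_1)$ at $z_0$ are elements of $\Z_2$ that
differ from $1$ by valuation at least $7/3$. They are thus $1$ modulo
$8$. The values of $1+4h_2$ and $N(1+4h_2)$ at $z_0$ agree modulo $8$.
It follows that $(Ng''/g'')(z_0)$ is a square.

In additive notation $Ng''/g''$ is $N^2(N-1)^2(N-3)g$, and this
operator is $N^2+N^3+N^4+N^5$ modulo $2$. Taking $g=g_m$, we see that
$g_{4m}g_{8m}g_{16m}g_{32m}$ has a square value at $z_0$. So
$Q=X_2^2+X_2^3+X_2^4+X_2^5$ will do.
\end{proof}

We also record a simpler expression for $\theta_p(m)$ when $3|m$. An
isogeny of odd degree induces an isomorphism on $2$-torsion, so it
preserves the discriminant modulo squares. For a given $2$-primary part
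of $C$, there is an even number of choices for the odd part. Hence the
product of the norms of the $\Delta(E/C)$ is a square in $\Q_p$, and the
projection formula gives
\begin{equation}\label{eq:simpler}
  \theta_p(m)=(\Phi_m(j,j'),c_6')_{\Q_p}
  +\sum_{|C|=m}\big((j'-j(E/C))\Delta',\,c_6(E/C)\big)_{\Q_p(C)}.
\end{equation}

We now treat the three possible types of reduction of $E$ at a prime
$p\in S$.

\begin{Lemma}\label{lem:mult}
If $E$ has potentially multiplicative reduction at $p$, then
$\theta_p-W_p$ is negligible.
\end{Lemma}

\begin{proof}
We use the theory of the Tate curve \cite[Chapter V]{Silverman}. On a
Tate curve, $-c_6$ is a square, and the discriminant is the parameter
times a square. The curve $E$ is the twist by $-c_6$ of the Tate curve
with parameter $q$. So $E/C$ is the twist by $-c_6$ of a Tate curve
with some parameter $q_C\in\Q_p(C)$. Modulo squares, $c_6(E/C)=c_6$ and
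$\Delta(E/C)=q_C$. For $3|m$, the product of the $q_C$ is therefore a
square, and \eqref{eq:simpler} becomes
$$
  \theta_p(m)=(\Phi_m(j,j'),c_6c_6')
  =\Big(\prod_Cq_C(J(q_C)-j'),\,c_6c_6'\Big),
$$
where $J(z)=z^{-1}+744+\cdots$.

If $j'$ is integral, put $U(z)=z(J(z)-j')$. Otherwise $j'=J(q')$, and
we define $U$ by $z(J(z)-j')=(1-z/q')U(z)$. In both cases
$U\in1+z\Z_p[[z]]$. As $C$ runs over all subgroups of order $m$, cyclic
or not, $q_C$ runs over the roots of $z^b=q^a$ for $ab=m$. The product
of $1-z/q'$ over the roots of one such equation is $1-q^aq'^{-b}$. By
M\"obius inversion we obtain, for $3|m$,
$$
  \theta_p(m)-W_p(m)=(g_m(q),c_6c_6'),\qquad g_m(q)=\prod_CU(q_C).
$$
Here $g_m$ is a power series in $1+z\Z_p[[z]]$. For odd $p$, the value
$g_m(q)$ is a square. For $p=2$, take $P=(Y-z^2)(Y^2-z)$. Then
$Ng_m=g_{2m}g_{m/2}^2$ for $4|m$, and Lemma \ref{lem:norm} applies.
\end{proof}

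\begin{Lemma}\label{lem:ord}
If $E$ has potentially good ordinary reduction at $p$, then $\theta_p$
is negligible.
\end{Lemma}

\begin{proof}
We first find a prime $r\equiv11\bmod12$, different from $p$, such that
\begin{equation}\label{eq:far}
  |j(A/C)-j'|=\max(1,|j'|)
\end{equation}
for every $A$ over $\ol\Q_p$ with $|j(A)-j|<1$ and every cyclic
subgroup $C$ of order divisible by $r$. Any $r$ will do, unless $E'$
has potentially good reduction and the two reductions are isogenous
over $\ol\F_p$. In that case, let $K$ be their endomorphism algebra.
Choose $r\equiv-1$ modulo $12$ times the discriminant of $K$, prime to
the conductors of both endomorphism rings. Then $r$ is inert in $K$,
and an isogeny between the reductions induces an $\cO_K$-linear map on
$r$-adic Tate modules. Its cokernel cannot be a nontrivial cyclic
group. This proves \eqref{eq:far}.

Note also that for $p\le3$, the numbers $j$ and $j-1728$ are units. In
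that case $E$ is a quadratic twist of a curve over $\Q_p$ with good
reduction.

\emph{Suppose that $p$ is odd.} Let $C\subset E$ be cyclic of order
$p^n$, and put $k=\Q_p(C)$. We claim that $E$ and $E/C$ have equations
$y^2=F_0(x)$ and $y^2=F_1(x)$ over $k$ such that, for some
$u\in\ol\Q_p^\times$, the two monic cubics $u^{-6}F_i(u^2x)$ are
integral and have the same separable reduction. The point is that on an
ordinary elliptic curve over $\F_p$, the kernel of any isogeny of
degree $p$ is that of the Frobenius endomorphism or of its dual $V$.

If $E$ has good reduction, it follows that $E$ and $E/C$ have
isomorphic reductions over the residue field of $k$, and the claim
holds with $u=1$. The claim is preserved by quadratic twists, so this
settles $p=3$.

Let $p\ge5$, and let $\omega_0$ be a nonzero invariant differential on
$E$ over $\Q_p$. For a suitable power $u$ of $p^{1/12}$, the pair
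$(E,u\omega_0)$ has good reduction $(\ol E,\ol\omega)$, defined over
$\F_p$. Choose $\gamma\in\Z_p^\times$ with
$V^*\ol\omega=\gamma\ol\omega$. Factor $E\to E/C$ into isogenies
$\phi_i:E_i\to E_{i+1}$ of degree $p$ over $k$. Suppose that $\omega_i$
is a differential over $k$ such that $(E_i,u\omega_i)$ reduces to
$(\ol E,\ol\omega)$ over $\ol\F_p$. Identify the reduction of $E_{i+1}$
with $\ol E$ so that either $\phi_i$ or its dual $\hat\phi_i$ reduces
to $V$. Define $\omega_{i+1}$ by $\phi_i^*\omega_{i+1}=\gamma\omega_i$
in the first case, and by $\hat\phi_i^*\omega_i=\gamma\omega_{i+1}$ in
the second. Then $(E_{i+1},u\omega_{i+1})$ again reduces to
$(\ol E,\ol\omega)$. The short Weierstrass equations determined by
$(E,\omega_0)$ and $(E/C,\omega_n)$ now satisfy the claim.

Let $m=p^nm'$ with $n\ge1$, $p\nmid m'$, and $r|m'$. By the claim and
\eqref{eq:far}, Lemma \ref{lem:deform} applies and gives
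$$
  \theta_k(E/C,m')=\theta_k(E,m')=[k:\Q_p]\,\theta_p(m').
$$
Then \eqref{eq:coprime} yields $\theta_p(m)=\psi(p^n)\theta_p(m')=0$.
So $\theta_p$ vanishes on the multiples of $pr$.

\emph{Suppose that $p=2$}, and let $12r|m$. Let $E$ be the twist by
$D\in\Q_2^\times$ of a curve with good reduction. For a minimal
equation with good ordinary reduction over a $2$-adic field, $a_1$ is a
unit and $-c_6\equiv a_1^6\bmod4$. So the square root of $-Dc_6(E/C)$
generates an unramified extension of $\Q_2(C)$, and
$(x,c_6(E/C))=(x,-D)$ for every unit $x$. Choose $w\in\Q_2^\times$ with
$|w|=|\Delta'|\max(1,|j'|)$. By \eqref{eq:far}, we may take
$x=(j'-j(E/C))\Delta'/w$. Since $\psi(m)$ is even, \eqref{eq:simpler}
becomes
$$
  \theta_2(m)=(g_m(j-1),-Dc_6')+(g_m^*(j-1),w),
$$
where
$$
  g_m(z)=\Phi_m(1+z,j'),\qquad
  g_m^*(z)=\prod_C\frac{c_6(A/C,\omega_C)}{c_6(A,\omega)}.
$$
In the last product $j(A)=1+z$, and $\omega_C$ is the differential on
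$A/C$ that pulls back to $\omega$. The product does not depend on
$\omega$, and it is a rational function of $z$ over $\Q$.

Neither function has a zero or pole in the disc $|z|<1$. For $g_m$ this
is \eqref{eq:far}. For $g_m^*$ it holds for every $m$, because a curve
with $c_6=0$ is potentially supersingular at $2$. So both functions lie
in $G$. By Kronecker's congruence, we may take $P=\Phi_2(1+z,1+Y)$. The
description of composite isogenies used for \eqref{eq:hecke} gives
$$
  Ng_m=g_{2m}\,g_{m/2}^2,\qquad
  Ng_m^*=g_{2m}^*\big(2^{6\psi(m/2)}g_{m/2}^*\big)^2(g_2^*)^{-\psi(m)}.
$$
Lemma \ref{lem:norm} now applies to both terms of $\theta_2(m)$.
\end{proof}

For an elliptic curve $A$ over $\ol\Q_p$ with supersingular reduction,
let $h(A)\in(0,1]$ be the valuation of the Hasse invariant of its
smooth model modulo $p$, truncated at $\ord_pp=1$. It is unchanged by
isogenies of degree prime to $p$. Such a curve has at most one
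canonical subgroup of order $p$, and we use the following part of the
theorem of Katz and Lubin.

\begin{theorem}[{\cite[Theorem 3.10.7]{Katz}, \cite[Theorem 3.3]{Buzzard}}]
\label{thm:KL}
If $C\subset A$ has order $p$ and is not canonical, then
$h(A/C)\le h(A)/p$, and $A[p]/C$ is the canonical subgroup of $A/C$.
\end{theorem}

\begin{Lemma}\label{lem:ss}
If $E$ has potentially good supersingular reduction at $p$, then
$\theta_p$ is negligible.
\end{Lemma}

\begin{proof}
Suppose that two curves with supersingular reduction are linked by a
cyclic isogeny whose degree is divisible by $p^{2n}$. Factor its
$p$-part into a chain of $p$-isogenies, and take a curve at least $n$
steps from both ends. One of the two directions from this curve begins
with a subgroup that is not canonical. By Theorem \ref{thm:KL}, the
same is true of every later step in that direction. So one of the two
original curves has $h\le p^{-n}$.

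Choose $r\in\{2,3\}$ different from $p$. Let $k_0$ be a finite Galois
extension of $\Q_p$ over which $E$ has good reduction and the Frobenius
endomorphism is an integer. Then every subgroup of $E$ of $r$-power
order is defined over $k_0$. For a field $k$ between $\Q_p$ and $k_0$,
let $Z_k$ be the set of $(a,b)\in\cO_k^2$, with $\ord_ka<4$ or
$\ord_kb<6$, such that $y^2=x^3+ax+b$ is a potentially supersingular
elliptic curve. Every potentially supersingular curve over $k$ has such
an equation. The set $Z_k$ is compact, since integrality of the
$j$-invariant keeps the discriminant away from $0$.

Each point of $Z_k$ is the center of a polydisc in $\ol k{}^2$ on which
the curves have smooth models that are congruent modulo $p$. In
particular $h$ is constant there. Shrink each polydisc by the factor
$|4|$, and cover $Z_k$ by finitely many of the smaller polydiscs. Do
this for each of the finitely many fields $k$. Choose $n$ so that
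$p^{-n}$ is less than all the values of $h$ that occur, and less than
$h(E')$ if $E'$ is potentially supersingular. By the first paragraph,
for $p^{2n}|m$ the function $\Phi_m(j(\cdot),j')$ has no zero on the
larger polydiscs. By Lemma \ref{lem:deform}, $\theta_k(\cdot,m)$ is
constant on the $k$-points of each smaller one. Therefore the functions
$m\mapsto\theta_k(A,m)$ on the multiples of $p^{2n}$, with
$k\subset k_0$ and $A$ potentially supersingular over $k$, span a
finite vector space over $\F_2$.

Let $G_i(m)$ be the sum of $\theta_k(A,m)$ over the Galois orbits of
chains of $i$ isogenies of degree $r$ starting at $E$, where $k$ is the
field of definition of the chain and $A$ is its last curve. All the
$G_i$ lie in this finite space. So $G_i=G_{i'}$ on the multiples of
$p^{2n}$ for some $i<i'$. By \eqref{eq:hecke},
$G_i=(X_r+rX_r^{-1})^i\theta_p$ on the multiples of $r^{i+1}$. Hence
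the monic polynomial
$$
  Q=X_r^{i'}\big((X_r+rX_r^{-1})^{i'}-(X_r+rX_r^{-1})^i\big)
$$
kills $\theta_p$ on the multiples of $rp^{2n}$.
\end{proof}

Lemmas \ref{lem:mult}, \ref{lem:ord}, and \ref{lem:ss} together prove
Proposition \ref{prop:bad}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

If $E$ and $E'$ are geometrically isogenous, they have infinitely many
common supersingular primes by \cite{Elkies1}. If both have complex
multiplication, they are both supersingular at the good primes that are
inert in both fields. So we may assume that the hypotheses of Section
\ref{sec:symbol} hold.

Suppose that $a_p(E)=-a_p(E')$ for only finitely many $p$, and choose
$S$ to contain all these primes. By Proposition \ref{prop:bad},
$\sum_{p\in S}(\theta_p-W_p)$ is negligible. In view of
\eqref{eq:reciprocity}, there are then a nonempty finite set $R$ of
integers of the form $2^a3^b$ and an integer $M\in\cN$ such that
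\begin{equation}\label{eq:final}
  \sum_{\rho\in R}\theta_\infty(\rho m)
  +\sum_{\rho\in R}\sum_{p\in S}W_p(\rho m)
  +\sum_{\rho\in R}\sum_{p\notin S}\theta_p(\rho m)=0
\end{equation}
for all multiples $m$ of $M$. We may assume that $24M_0$ divides $M$.

With $\xi$ and $\delta$ as in Proposition \ref{prop:real}, let $x_0$ be
the largest of the numbers $2^{-\delta}\rho\,\xi^{\pm1}$ for
$\rho\in R$. It is irrational, and since $\xi\ne1$ it comes from only
one choice of $\rho$ and of the sign. For each $p$ at which $j$ and
$j'$ are both nonintegral, put $\kappa_p=\ord_pq'/\ord_pq$. The numbers
\begin{equation}\label{eq:walls}
  \rho\,\kappa_p^{\pm1}/c^2\qquad(\rho\in R,\ c\in\Z_{>0})
\end{equation}
are rational and accumulate only at $0$. Fix a compact interval
$I\subset(0,\infty)$, with $x_0$ in its interior, that contains none of
them and no other number $2^{-\delta}\rho\,\xi^{\pm1}$.

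We apply \eqref{eq:final} to
$$
  m=M^n\ell,\qquad\ell\equiv11\bmod12\text{ prime},\qquad
  x=\ell/M^n\in I,
$$
where $n$ is large. Then $\ell\nmid M$ and $\rho m\in\cN$. We examine
how the three sums depend on $\ell$ for fixed $n$.

\emph{The first sum takes different values for $x<x_0$ and for
$x>x_0$.} Put $B=\rho M^n/2^\delta$. The coprime factorizations of
$B\ell$ are $\{a,b\}=\{\ell b_1,B/b_1\}$, where $b_1|B$ and
$\gcd(b_1,B/b_1)=1$. The ratio of these two factors is
$2^\delta xb_1^2/\rho$. If $b_1>1$, then $b_1\ge2^n$. For large $n$,
exactly one of the two orderings then satisfies $a\xi<b$, whatever $x$
is. If $b_1=1$, one ordering is counted when
$x<2^{-\delta}\rho\,\xi^{-1}$, and the other when
$x>2^{-\delta}\rho\,\xi$. Among these conditions, for all $\rho\in R$,
exactly one changes on $I$, and it does so at $x_0$. The assertion
follows from Proposition \ref{prop:real}.

\emph{The second sum does not depend on $\ell$.} In the expression
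\eqref{eq:W} for $W_p(\rho m)$, the pair $(a,b)$ is $(\ell a_0,b_0)$ or
$(b_0,\ell a_0)$, where $a_0b_0e^2=\rho M^n$. Thus
$(a/b)^{\pm1}=x(a_0e)^2/\rho$. As $I$ avoids the numbers
\eqref{eq:walls}, the sign of $a-\kappa_pb$ does not depend on $x$, and
$a/b$ is bounded away from $\kappa_p$, uniformly in $n$. So
$|a-\kappa_pb|\gg\max(a,b)\ge\ell$. For large $n$, the number
$1-q^aq'^{-b}$ is therefore equal, modulo squares, to $1$ or to
$-q^aq'^{-b}$, according to this sign. Since $\ell$ is odd, its square
class does not depend on $\ell$.

\emph{The third sum vanishes for all but $o(M^n/n)$ of the primes
$\ell$.} Suppose that $\theta_p(\rho m)\ne0$ for some $\rho\in R$ and
$p\notin S$. Let $d$, $f$, and $f'$ be as in Proposition
\ref{prop:good}. Then $ff'=B'\ell$, where $B'$ is $\rho M^n$ or
$\rho M^n/d$. In particular $p$ determines $\ell$, which is the only
prime factor of $ff'$ not dividing $M$.

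Exactly one of $f$ and $f'$ is prime to $\ell$. Call it $f_*$, and let
$A\in\{E,E'\}$ be the curve to which it belongs. We have $f_*|B'$ and
$\gcd(f_*,B'/f_*)=1$, so the number of possibilities for $f_*$ is
bounded independently of $n$. Since $M_0$ divides $B'$ but neither $f$
nor $f'$, the number $f_*$ is neither $1$ nor $B'$. Every prime factor
of $B'$ occurs in it with exponent at least $n-1$. Hence
$$
  2^{n-1}\le f_*\le\rho M^n/2^{n-1}.
$$

For large $n$, the lower bound shows that $A$ has no complex
multiplication, because the conductors of the ordinary reductions of a
CM curve are bounded. The reduction of $A$ has a cyclic isogeny of
degree $f_*$ to a curve with endomorphism ring $\cO_{K_d}$. The
$j$-invariant $j_d$ of that curve is $1728$ for $d=2$ and $0$ for
$d=3$. So $p$ divides the numerator of the nonzero rational number
$\Phi_{f_*}(j(A),j_d)$. By Cohen's theorem \cite{Cohen}, the logarithm
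of the largest coefficient of $\Phi_f$ is $O(\psi(f)\log f)$ for
$f\ge2$. The numerator therefore has $O(f_*^{1+\epsilon})$ prime
factors, for any fixed $\epsilon>0$. It follows that the number of
possible $p$, and hence of possible $\ell$, is
$O((M/2)^{n(1+\epsilon)})$. For small $\epsilon$, this is $o(M^n/n)$.

By the prime number theorem for arithmetic progressions, there are
$\gg M^n/n$ primes $\ell\equiv11\bmod12$ with $x\in I$ on each side of
$x_0$. For large $n$, we can thus choose one on each side for which the
third sum vanishes. For these two primes, the second sums in
\eqref{eq:final} agree and the first sums differ. This is a
contradiction, and Theorem \ref{thm:main} is proved. \qed

\section{Further abelian surfaces}\label{sec:further}

Theorem \ref{thm:main} covers the abelian surfaces that are not simple
over $\Q$. Those that split only over an extension are handled by the
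theorems of Chebotarev and Elkies.

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
The absolute Galois group of $\Q$ acts on
$\mathcal A=\End(A_{\ol\Q})\otimes\Q$ through a finite group $\Gamma$
of automorphisms. Suppose that $\gamma(\phi)=-\phi$ for some
$\gamma\in\Gamma$ and $\phi\in\mathcal A^\times$. Any Frobenius element
with image $\gamma$ then anticommutes with $\phi$ on the rational Tate
module, so it has trace $0$. In this situation Chebotarev's theorem
gives the result.

If $A_{\ol\Q}$ is isogenous to a product of two nonisogenous elliptic
curves, then $\mathcal A$ has two primitive idempotents $e_1$ and
$e_2$. If $\Gamma$ exchanges them, take $\phi=e_1-e_2$. Otherwise $A$
is isogenous over $\Q$ to a product, and Theorem \ref{thm:main}
applies.

If $\mathcal A=M(2,K)$ with $K=\Q(\sqrt D)$ imaginary quadratic, then
the center acts on the tangent space by scalars. So complex conjugation
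sends $\phi=\sqrt D$ to $-\phi$.

The remaining case is $\mathcal A=M(2,\Q)$, with
$\Gamma\subset\mathrm{PGL}(2,\Q)$. An element of order $2$ in $\Gamma$
is conjugation by a matrix of trace $0$, and such a matrix anticommutes
with some invertible $\phi$. If instead $\Gamma$ has odd order, then
$A$ is isogenous to the square of an elliptic curve over a number field
of odd degree. By \cite{Elkies2}, $A$ is supersingular at infinitely
many primes $p$. At these primes $p$ divides $a_p(A)$ and
$|a_p(A)|\le4\sqrt p$, so $a_p(A)=0$ once $p>16$.

The statement about curves follows by applying this to the Jacobian.
\end{proof}

\end{document}
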